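\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\roi}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}{[\tfrac1p]}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}

\title{$p$-adic vanishing cycles and coniveau}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of the generalised Hodge conjecture for smooth projective varieties over $p$-adic fields, with supports taken in the special fibre of any projective model. Up to a twist of a potentially unramified quotient, this coniveau is determined by Hodge--Tate weights. For good reduction, not necessarily ordinary, we determine the filtration defined by the spectral sequence of $p$-adic vanishing cycles, which of its terms are finite, and when it degenerates.
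\end{abstract}

\tableofcontents

\section{Introduction}
This article concerns the global cohomology of $p$-adic vanishing cycles. The sheaves themselves are well understood: they are generated by symbols \cite{BK}, and they can be recovered as Frobenius-fixed points of integral cohomology theories \cite{GH,Morrow,BMS2}. S.~Bloch and K.~Kato studied them in order to cut the $p$-adic \'etale cohomology of a proper variety into pieces, and identified these pieces when the reduction is ordinary. We ask what the pieces are in general, and what they say about the supports of cohomology classes. The fixed point description lets us treat both questions.

Let $C$ be a complete algebraically closed extension of $\Q_p$, with ring of integers $\roi$ and residue field $k$. For the first theorem $C$ is the completed algebraic closure of a complete discretely valued field $K$ with perfect residue field. Let $\cX$ be a flat projective $\roi_K$-scheme whose generic fibre is smooth and geometrically connected. We impose no condition on its singularities. Put $X=\cX_C$ and $Y=\cX_k$.

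A class in $H^n(X,\Z/p^N)$ is {\em supported on} a closed subset $Z\subseteq Y$ if it vanishes on the tube of $Y\setminus Z$, that is, on the analytic open set of points of $X$ which specialise outside $Z$. Let
\[N^cH^n(X,\Q_p)\subseteq H^n(X,\Q_p)\]
be the span of those $x\in H^n(X,\Z_p)$ such that, for every $N$, the class $x$ mod $p^N$ is supported on some closed subset of $Y$ of codimension $\ge c$. We normalise Hodge--Tate weights so that $H^{n-t}(X,\Omega^t)$ contributes the weight $t$. The generalised Hodge conjecture \cite{Gro} suggests that $N^c$ should be the largest subrepresentation with weights $\le n-c$. This is true up to a quotient having a single weight:

\begin{theorem}\label{thm_supports}
Let $W\subseteq H^n(X,\Q_p)$ be a $G_K$-subrepresentation, and let $0\le c\le n$.
\begin{enumerate}
\item If $W\subseteq N^cH^n(X,\Q_p)$, then the Hodge--Tate weights of $W$ are $\le n-c$.
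\item If the Hodge--Tate weights of $W$ are $\le n-c$, and no non-zero quotient of $W$ has all its weights equal to $n-c$, then $W\subseteq N^cH^n(X,\Q_p)$.
\end{enumerate}
\end{theorem}

By a theorem of S.~Sen, the quotients excluded in (ii) are Tate twists of potentially unramified representations. They have to be excluded; see Section \ref{subsection_sharp}. The supports lie in the special fibre and may depend on $N$, so the theorem makes no claim about algebraic cycles on $X$.

For the other results $C$ is arbitrary and $\fX$ is a smooth proper formal scheme over $\roi$, with generic fibre $X$ and special fibre $Y$. Let $\nu:X_{\text{pro\'et}}\to Y_{\text{\'et}}$ be the projection. The spectral sequence of vanishing cycles is
\begin{equation}\label{ss}
E_2^{s,t}=H^s(Y,R^t\nu_*\Z/p^N)\Longrightarrow H^{s+t}(X,\Z/p^N).
\end{equation}
It comes from the filtered complex $R\Gamma(Y,\tau^{\le\bullet}R\nu_*\Z/p^N)$, whose derived limit over $N$ defines a version with coefficients in $\Z_p$. Write $\Fil^cH^n$ for the resulting filtrations, so that $\Fil^c/\Fil^{c+1}=E_\infty^{c,n-c}$.

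Let $H^n_{A_{\inf}}(\fX)$ be the cohomology of \cite{BMS1}, and let $\mu,\xi\in A_{\inf}$ be the usual elements. After inverting $\mu$ this cohomology becomes $H^n(X,\Z_p)\otimes A_{\inf}[\tfrac1\mu]$. The filtration $\Fil^\bullet$ measures the order of the pole of an \'etale class:

\begin{theorem}\label{thm_filtration}
Let $0\le c\le n$.
\begin{enumerate}
\item A class $x\in H^n(X,\Q_p)$ lies in $\Fil^c$ if and only if $\xi^{n-c}x\in H^n_{A_{\inf}}(\fX)\otimes B_{\rm dR}^+$. In particular, if $\fX$ is defined over $\roi_K$, then $\Fil^c$ is the largest subrepresentation with Hodge--Tate weights $\le n-c$.
\item Suppose that all $H^s(\fX,\Omega^t)$ are torsion-free. Then $x\in H^n(X,\Z/p^N)$ lies in $\Fil^c$ if and only if $\mu^{n-c}x\in H^n_{A_{\inf}}(\fX)/p^N$.
\end{enumerate}
\end{theorem}

The abutment of (\ref{ss}) is finite, but its terms need not be. Which ones are finite depends only on the de Rham--Witt complex of the special fibre. Recall that $Y$ is {\em Hodge--Witt} if all $H^s(Y,W\Omega^t_Y)$ are finitely generated over $W(k)$. This holds for ordinary varieties and for K3 surfaces of finite height.

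\begin{theorem}\label{thm_finite}
The group $H^s(Y,R^t\nu_*\Z/p)$ is finite if and only if both maps
\[d:H^s(Y,W\Omega_Y^{t-1})\to H^s(Y,W\Omega_Y^t),\qquad d:H^{s+2}(Y,W\Omega_Y^{t-2})\to H^{s+2}(Y,W\Omega_Y^{t-1})\]
are zero. For any $N\ge1$, all the terms of (\ref{ss}) are finite if and only if $Y$ is Hodge--Witt.
\end{theorem}

Finally, put $h^{t,s}=\dim_CH^s(X,\Omega^t)$, and let $m^{t,s}=\sum_\lambda\max(0,1-|\lambda-t|)$ be the slope numbers of $Y$. Here $\lambda$ runs through the slopes of $H^{s+t}_{\rm crys}(Y/W(k))\ip$, counted with multiplicity.

\begin{theorem}\label{thm_degeneration}
The following are equivalent, and they hold if $Y$ is Hodge--Witt:
\begin{enumerate}
\item the $\Z_p$-version of (\ref{ss}) degenerates at $E_2$ after inverting $p$;
\item its $E_2$-terms are finite dimensional after inverting $p$;
\item $h^{t,s}=m^{t,s}$ for all $s,t$.
\end{enumerate}
If all $H^s(\fX,\Omega^t)$ are torsion-free, then these conditions are also equivalent to $Y$ being Hodge--Witt, and to degeneration at $E_2$ with any one of the coefficient rings $\Z/p^N$, $\Z_p$.
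\end{theorem}

None of the theorems restricts $p$, the dimension or the ramification. The closest earlier results known to us are the following. For ordinary reduction, degeneration modulo torsion and the description of the filtration are due to Bloch--Kato \cite{BK}. Bloch--Esnault \cite{BE} used this to show that holomorphic forms obstruct the vanishing of \'etale classes at the generic point. Prismatic methods have since given non-vanishing results of this kind without ordinarity \cite{FKW,ANP}. These are precursors of Theorem \ref{thm_supports}(i) for $c=1$; the main point here is the converse.

Syntomic cohomology gives access to the truncations $\tau^{\le j}R\nu_*$ in general \cite{Kato,Tsuji,CN,AMMN}, and Theorem \ref{thm_filtration}(i) could also be approached through the exact sequences in \cite{CN,AMMN}. Our proof of Theorem \ref{thm_finite} carries over to $\roi^\flat$ the idea of J.~Milne and of Illusie--Raynaud \cite{Milne,IR} that Frobenius-fixed points should be treated as points of unipotent groups.

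\subsubsection*{Layout of the paper}
Section \ref{section_prelim} collects what we use about $A_{\inf}$-cohomology and writes down the complexes of Frobenius-fixed points. Section \ref{subsection_poles} computes their image in \'etale cohomology, which gives Theorem \ref{thm_filtration}. The two halves of Theorem \ref{thm_supports} are proved in Sections \ref{subsection_existence} and \ref{subsection_necessity}. Theorems \ref{thm_finite} and \ref{thm_degeneration} are proved in Sections \ref{subsection_finite} and \ref{subsection_degeneration}. They rest on some elementary facts about additive equations, which are placed in the Appendix. Section \ref{section_addendum} contains examples.

\section{Preliminaries}\label{section_prelim}
Put $A=A_{\inf}=W(\roi^\flat)$ and $B=B_{\rm dR}^+$. Fix $\varepsilon=(1,\zeta_p,\dots)\in\roi^\flat$, use it to trivialise all twists, and set
\[\mu=[\varepsilon]-1,\qquad\varpi=\phi^{-1}(\mu),\qquad\xi=\mu/\varpi.\]
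Thus $A/\xi=\roi$, and $A_{(\xi)}$ is a discrete valuation ring with completion $B$, in which $\varpi$ is a unit. The map $A\to W(k)$ sends $\mu,\varpi$ to $0$ and $\xi$ to $p$. Quotients and tensor products of complexes are derived.

Until the end of Section \ref{subsection_existence}, $\fX$ is a proper formal $\roi$-scheme of pure relative dimension $d$. It is either smooth or the completed base change of a strictly semistable $\roi_K$-scheme. In the second case $\Omega^t$ denotes logarithmic forms.

\subsection{$A_{\inf}$-cohomology}
Let $\Delta=L\eta_\varpi R\nu_*\mathbb A_{\inf,X}$. Then $A\Omega_\fX=L\eta_\xi\Delta$, and Frobenius is a semilinear isomorphism $\phi:\Delta\simeq A\Omega_\fX$. We use the following results of \cite{BMS1} in the smooth case and of \cite{CK} in the semistable case. Write $V=V^n=H^n(X,\Q_p)$ and $b_n=\dim V$.
\begin{itemize}
\item[(A1)] $\Delta$ is derived $(p,\xi)$-complete, and $\Delta/\xi\simeq\widetilde\Omega:=L\eta_{\zeta_p-1}R\nu_*\widehat\roi_X^+$ has cohomology sheaves $\Omega^t$. The complex $R\Gamma(Y,\Delta)$ is perfect over $A$.
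\item[(A2)] $H=H^n(Y,A\Omega_\fX)$ is a Breuil--Kisin--Fargues module, so $H\ip$ is finite free. The map $A\Omega_\fX\to R\nu_*\mathbb A_{\inf,X}$ gives a $\phi$-equivariant identification $H[\tfrac1\mu]=H^n(X,\Z_p)\otimes A[\tfrac1\mu]$.
\item[(A3)] $b_n=\sum_{s+t=n}h^{t,s}$.
\item[(A4)] If $\fX$ is defined over $\roi_K$, then the lattice $\Xi:=H\otimes_AB\subseteq V\otimes B$ equals $D_{\rm dR}(V)\otimes_KB$.
\end{itemize}
For $j\ge0$ we define
\[V_j=\{x\in V:\xi^jx\in\Xi\}.\]
In the situation of (A4), a subrepresentation $W$ satisfies $\Xi\cap(W\otimes B)=D_{\rm dR}(W)\otimes B$ and $W\otimes B=\sum_i\xi^{-i}\Fil^iD_{\rm dR}(W)\otimes B$. So $V_j$ is then the largest subrepresentation with Hodge--Tate weights $\le j$.

\subsection{The complexes $\Delta_j$ and their fixed points}
Represent $\Delta$ by a complex $E$ of $\xi$-torsion-free sheaves of $A$-modules in degrees $\ge0$, and put $Z^i=\{a\in E^i:da\in\xi E^{i+1}\}$. For $j\in\Z$ define a subcomplex $\Delta_j\subseteq E$ by
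\[\Delta_j^i=E^i\quad(i<j),\qquad\Delta_j^i=\xi^{i-j}Z^i\quad(i\ge j).\]
Then $\xi\Delta_j\subseteq\Delta_{j-1}\subseteq\Delta_j$ and $\Delta_0=A\Omega_\fX$. These are gauge complexes as in the proof of Mazur's theorem in \cite[\S8]{BO}. Let $\Omega^\bullet$ denote $H^\bullet(E/\xi)$ with its Bockstein differential.

\begin{lemma}\label{lemma_gauge}
We have $\Delta_j/\xi\Delta_{j+1}=\tau^{\le j}\widetilde\Omega$ and $\Delta_j/\Delta_{j-1}\simeq\Omega^{\ge j}$. Under the second identification, $\xi:\Delta_{j+1}/\Delta_j\to\Delta_j/\Delta_{j-1}$ is the inclusion $\Omega^{\ge j+1}\subseteq\Omega^{\ge j}$.
\end{lemma}
\begin{proof}
The first equality holds termwise. For the second, send $\xi^{i-j}a\in\Delta_j^i$ to the class of $a$ in $H^i(E/\xi)$ when $i\ge j$. This is a surjection of complexes, compatible with $\xi$ as stated. Its kernel is $E^{j-1}/Z^{j-1}$ in degree $j-1$, and $(\xi E^i+dE^{i-1})/\xi Z^i$ in degree $i\ge j$. The differentials of the kernel are $e\mapsto de$ and $\xi e+de'\mapsto de$ respectively. Since $de\in\xi Z^{i+1}$ implies $e\in Z^i$, the kernel is acyclic.
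\end{proof}

It follows that $\Delta_j\simeq\Delta$ for $j\ge d$, that each $\Delta_j$ is derived $(p,\xi)$-complete, and that each $R\Gamma(Y,\Delta_j)$ is perfect. Factoring multiplication by $\xi$ through $\Delta_{j-1}$, we also see that $\Delta_j/\xi$ has a finite filtration with graded pieces $\Omega^t[-t]$, one for each $t=0,\dots,d$.

For $j\ge0$ put
\[\cS(j)=\fib(\phi-\xi^j:\Delta_j\To\Delta_0),\qquad S(j)=R\Gamma(Y,\cS(j)),\]
where $\phi$ stands for the composite $\Delta_j\to\Delta\simeq\Delta_0$. Map $\Delta_j/p^N$ and $\Delta_0/p^N$ to $R\nu_*W_N(\widehat\roi_{X^\flat})$ by $\varpi^{-j}$, respectively $\mu^{-j}$, times the canonical map. This turns $\phi-\xi^j$ into $\phi-1$, so the Artin--Schreier--Witt sequence gives maps
\[\rho:\cS(j)/p^N\To R\nu_*\Z/p^N,\qquad\rho:S(j)\To R\Gamma(X,\Z_p).\]
They are compatible with the transition maps $\cS(j-1)\to\cS(j)$, which are $\varpi$ on the source and $\mu$ on the target. The primitive comparison theorem says that $H^n(X,W_N(\widehat\roi_{X^\flat}))=H^n(X,\Z/p^N)\otimes W_N(C^\flat)$. Hence $\rho$ is characterised on cohomology by
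\begin{equation}\label{eq_rho}
\rho(\sigma)=\varpi^{-j}z,\qquad\text{where $z$ is the image of $\sigma$ in the cohomology of $\Delta_j$.}
\end{equation}

Suppose that $\fX$ is smooth. Then $\xi^j\Delta_j\subseteq A\Omega_\fX$ is the Nygaard filtration \cite[\S9]{BMS2}, and $\cS(j)$ is the complex called $\Z_p(j)$ there. The following is the description of vanishing cycles as Frobenius-fixed points \cite[Thm.~1.2]{Morrow}, in the form given in \cite[Thm.~10.1]{BMS2}.

\begin{theorem}[Bhatt--Morrow--Scholze]\label{thm_BMS}
If $\fX$ is smooth, then $\rho$ induces $\cS(j)/p^N\simeq\tau^{\le j}R\nu_*\Z/p^N$.
\end{theorem}

Still for smooth $\fX$, let $k'\supseteq k$ be algebraically closed. The Nygaard filtration and its divided Frobenius commute with base change along $A\to W(k')$ \cite[\S5.1]{BL}, and in characteristic $p$ the fixed points are logarithmic forms \cite[Cor.~8.21]{BMS2}. Thus, naturally in $k'$,
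\begin{equation}\label{eq_special}
\fib\big(\phi-\xi^j:R\Gamma(Y,\Delta_j)\otimes_Ak'\to R\Gamma(Y,\Delta_0)\otimes_Ak'\big)\simeq R\Gamma(Y_{k'},\Omega^j_{\log})[-j].
\end{equation}

\section{The main theorems}

\subsection{Poles of \'etale classes}\label{subsection_poles}
Write $\Lambda_j=\Lambda_j^n=H^n(Y,\Delta_j)$ and $\Lambda_\infty=H^n(Y,\Delta)$, so that $\phi:\Lambda_\infty\simeq\Lambda_0$. Put
\[h^n_j=\sum_{t<j}(j-t)h^{t,n-t}.\]

\begin{lemma}\label{lemma_saturated}
Let $j\ge0$.
\begin{enumerate}
\item $\Lambda_j\ip$ embeds in $V\otimes A[\tfrac1{p\mu}]$, and there $\Lambda_j\ip=\Lambda_\infty\ip\cap\xi^{-j}\Lambda_0\ip$. The $B$-module $(\Lambda_0/\xi^j\Lambda_j)\ip$ has length $h_j^n$.
\item If all $H^s(\fX,\Omega^t)$ are torsion-free, then all $\Lambda_j$ are finite free, and $\Lambda_j=\Lambda_\infty\cap\xi^{-j}\Lambda_0$. The same formula holds for the modules $\Lambda_j/p^N=H^n(Y,\Delta_j/p^N)$.
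\end{enumerate}
\end{lemma}
\begin{proof}
(i): We invert $p$ throughout. Consider the exact sequence
\[0\To\Lambda_j^n/\xi\To H^n(Y,\Delta_j/\xi)\To\Lambda_j^{n+1}[\xi]\To0.\]
The middle term has dimension $\le b_n$, by (A3) and the filtration on $\Delta_j/\xi$. The left term has dimension $\ge b_n$, because $\Lambda^n_j\otimes A_{(\xi)}$ is finitely generated of rank $b_n$. Therefore no $\Lambda_j^n$ has $\xi$-torsion, and the spectral sequence of the filtration on $\Delta_j/\xi$ degenerates. Since $\Lambda_j[\tfrac1\xi]=\Lambda_0[\tfrac1\xi]$, we obtain the embedding from (A2).

Degeneration for $j=0$ says that $H^n(\Omega^{\ge i+1})\to H^n(\Omega^{\ge i})$ is injective. By Lemma \ref{lemma_gauge} this map is $\xi:\Lambda_{i+1}/\Lambda_i\to\Lambda_i/\Lambda_{i-1}$. So if $z\in\Lambda_i\setminus\Lambda_{i-1}$ with $i>j$, then $\xi^jz\notin\Lambda_{i-j-1}$, and in particular $\xi^jz\notin\Lambda_0$. This proves the formula. Degeneration for $j>d$ shows that $\Lambda_i/\xi\Lambda_{i+1}=H^n(\tau^{\le i}\widetilde\Omega)$ has dimension $\sum_{t\le i}h^{t,n-t}$. Summing over $0\le i<j$ gives the length.

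(ii): The spectral sequences above now consist of finite free $\roi$-modules, so they degenerate integrally. A minimal free complex representing $R\Gamma(Y,\Delta_j)$ therefore has rank $b_n$ in degree $n$. As $b_n$ is also the generic rank of its cohomology, its differentials vanish. Moreover $H^n(\Omega^{\ge i+1})\to H^n(\Omega^{\ge i})$ is a split injection of free modules. The argument of (i) thus applies both integrally and modulo $p^N$.
\end{proof}

Next we use Frobenius to spread a bound on the pole at $\xi$ to all the zeros of $\mu$.

\begin{lemma}\label{lemma_poles}
Let $W$ be a finite dimensional $\Q_p$-vector space. Let $L$ be a finite free $A\ip$-module with $L[\tfrac1\mu]=W\otimes A[\tfrac1{p\mu}]$ and $\phi^{-1}(L)[\tfrac1\xi]=L[\tfrac1\xi]$. If $x\in W$ and $\xi^jx\in L\otimes B$, then $\mu^jx\in L$.
\end{lemma}
\begin{proof}
Let $B_r$ be the completion of $A\ip$ along $\phi^{-r}(\xi)$. For $r\ge1$ the element $\xi$ is a unit in $B_r$, so $\phi^{-1}$ carries $L\otimes B_{r-1}$ onto $L\otimes B_r$. Hence $\phi^{-r}(\xi)^jx\in L\otimes B_r$ for all $r\ge0$. As $\phi^{-r}(\xi)$ divides $\mu$, every coordinate $f\in A[\tfrac1{p\mu}]$ of $\mu^jx$ in a basis of $L$ lies in all the rings $B_r$.

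Write $f=g/\mu^m$ with $g\in A\ip$. If $m\ge1$, then $g$ is killed by all the maps $\theta\phi^r$. These are the ghost components of the map $A\to W(\roi)$, whose kernel is $\mu A$ \cite[Lem.~3.23]{BMS1}. So $g\in\mu A\ip$, and we conclude by induction on $m$.
\end{proof}

Let $J_j^n$ be the cokernel of $\phi-\xi^j:\Lambda^n_j\ip\to\Lambda^n_0\ip$.

\begin{proposition}\label{prop_sequence}
For $j\ge0$ there is an exact sequence
\[0\To J_j^{n-1}\To H^n(S(j))\ip\xrightarrow{\ \rho\ }V^n_j\To0.\]
\end{proposition}
\begin{proof}
By (\ref{eq_rho}), we must show that the kernel of $\phi-\xi^j$ on $\Lambda_j\ip$ is $\varpi^jV_j$. If $z$ is in the kernel, then $x=\varpi^{-j}z$ is fixed by $\phi$, so it lies in $V$. Since $\mu^jx=\xi^jz\in\Xi$, it lies in $V_j$.

Conversely, let $x\in V_j$ and $z=\varpi^jx$. By Lemma \ref{lemma_poles}, the element $\phi(z)=\xi^jz=\mu^jx$ belongs to $\Lambda_0\ip$. So $z$ lies in $\Lambda_\infty\ip\cap\xi^{-j}\Lambda_0\ip$, which is $\Lambda_j\ip$ by Lemma \ref{lemma_saturated}.
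\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_filtration}]
Put $j=n-c$. By Theorem \ref{thm_BMS}, $\Fil^c$ is the image of $\rho$ in weight $j$, so (i) is the proposition. For (ii), formula (\ref{eq_rho}) shows that $x\in\Fil^c$ if and only if $\varpi^jx\in\Lambda_j/p^N$. Both $\phi$ and $\xi^j$ send $\varpi^jx$ to $\mu^jx$. By Lemma \ref{lemma_saturated}(ii), the condition is therefore equivalent to $\mu^jx\in\Lambda_0/p^N$.
\end{proof}

\subsection{Existence of supports}\label{subsection_existence}
On an affine open, $\cS(j)/p^N$ may have cohomology in degree $j+1$, which is one more than we can afford. The following lemma, a variant of the rigidity theorem \cite[Thm.~5.2]{AMMN}, shows that the excess comes from the special fibre. Let $I$ be the kernel of $A\to W(k)$, and put
\[\mathcal R_N(j)=\fib\big(\phi-\xi^j:\Delta_j\otimes_AI/p^N\To\Delta_0\otimes_AI/p^N\big).\]

\begin{lemma}\label{lemma_rigidity}
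For each affine open $U\subseteq Y$, the complex $R\Gamma(U,\mathcal R_N(j))$ lies in degrees $\le j$. Consequently each class in $H^{j+c}(Y,\mathcal R_N(j))$ vanishes outside a closed subset of codimension $\ge c$.
\end{lemma}
\begin{proof}
The module $I/p^N$ is a $\phi$-equivariant successive extension of copies of the maximal ideal $\mathfrak m^\flat\subseteq\roi^\flat$, which is the filtered union of the ideals $(a)$ with $0\ne a\in\mathfrak m^\flat$. We may thus replace $I/p^N$ by $(a)$.

Filter this ideal by the $(a^m)$, $m\ge1$. The induced filtration on sections over $U$ is complete. Since $\phi(a^m)\in(a^{m+1})$, Frobenius is zero on the graded pieces. Each graded piece is therefore
\[R\Gamma(U,\Delta_0/\xi^j\Delta_j)\otimes_A\roi^\flat/a\,[-1].\]
By Lemma \ref{lemma_gauge}, $\Delta_0/\xi^j\Delta_j$ is a successive extension of complexes $\Omega^t[-t]$ with $t\le j-1$. As $U$ is affine, the graded pieces lie in degrees $\le j$. So does their derived limit, because the transition maps on $H^j$ are surjective.

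Thus the direct image of $\mathcal R_N(j)$ on the Zariski site lies in degrees $\le j$. The colimit of its cohomology over the complements of closed subsets of codimension $\ge c$ is its cohomology on the space of points of codimension $<c$. This space is Noetherian of dimension $<c$, so the colimit vanishes in degree $j+c$.
\end{proof}

Let $D=\Lambda_0\ip\otimes_AW(k)$, an isocrystal over $k$. Lemma \ref{lemma_poles} allows us to define
\[\operatorname{sp}:V_j\To D^{\phi=p^j},\qquad x\mapsto(\mu^jx)\otimes1.\]

\begin{proposition}\label{prop_supports}
If $j=n-c$, then the kernel of $\operatorname{sp}$ is contained in $N^cH^n(X,\Q_p)$.
\end{proposition}
\begin{proof}
Let $\overline S(j)$ be the fibre of $\phi-\xi^j:R\Gamma(Y,\Delta_j)\otimes_AW(k)\to R\Gamma(Y,\Delta_0)\otimes_AW(k)$. After inverting $p$, the map $\xi^j$ identifies the source with the target, and the operator becomes $p^{-j}\phi-1$. This is surjective on any isocrystal over $k$, so $H^n(\overline S(j))\ip=D^{\phi=p^j}$.

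Let $x\in V_j$ with $\operatorname{sp}(x)=0$. After multiplying $x$ by a power of $p$, Proposition \ref{prop_sequence} provides $\sigma\in H^n(S(j))$ with $\rho(\sigma)=x$. Its image in $D^{\phi=p^j}$ is $\operatorname{sp}(x)$. After a further multiplication, $\sigma$ therefore lifts to the fibre of $S(j)\to\overline S(j)$. Modulo $p^N$ this fibre is $R\Gamma(Y,\mathcal R_N(j))$. Hence $\rho(\sigma)$ mod $p^N$ is in the image of the map induced by $\mathcal R_N(j)\to R\nu_*\Z/p^N$, for every $N$. Now apply Lemma \ref{lemma_rigidity}.
\end{proof}

\begin{lemma}\label{lemma_quotient}
Let $W\subseteq V_j$ be a subspace with $\operatorname{sp}(W)\ne0$, and put $\Xi_W=\Xi\cap(W\otimes B)$. Then there is a non-zero linear form $\lambda:W\to\Q_p$ such that $(\lambda\otimes1)(\Xi_W)\subseteq\xi^jB$.
\end{lemma}
\begin{proof}
By L.~Fargues' theorem \cite[Thm.~4.28]{BMS1}, finite free Breuil--Kisin--Fargues modules are equivalent to pairs consisting of a finite free $\Z_p$-module and a $B$-lattice in its extension to $B_{\rm dR}$. So there is such a module $L\subseteq\Lambda_0\ip$ with $L[\tfrac1{p\mu}]=W\otimes A[\tfrac1{p\mu}]$ and $L\otimes B=\Xi_W$. We have $\phi^{-1}(L)\otimes B=W\otimes B$, whence
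\[\xi^j\phi^{-1}(L)\subseteq L[\tfrac1\xi]\cap\Xi_W=L.\]
Thus $\psi=\xi^j\phi^{-1}$ acts on $L$, and $\Phi(f)=\phi\circ f\circ\psi$ is a $\phi$-semilinear operator on the dual $L^\vee$.

By Lemma \ref{lemma_poles} we have $\mu^jW\subseteq L\ip$, and $\psi$ fixes these elements. Since $\operatorname{sp}(W)\ne0$, the operator $\psi$ has a non-zero fixed vector in $L\otimes W(k)$. By the Dieudonn\'e--Manin classification, $\Phi$ has one in $L^\vee\otimes W(k)$. It lifts to a fixed vector $f\in L^\vee$. Indeed, $\Phi$ is topologically nilpotent on each element of $IL^\vee/p=\mathfrak m^\flat\otimes L^\vee$, so $\Phi-1$ is bijective on the $p$-complete module $IL^\vee$.

For $x\in W$, the element $\lambda(x):=f(\mu^jx)\in A\ip$ is fixed by $\phi$, so it lies in $\Q_p$. We have $\lambda\otimes1=\mu^jf$. This is non-zero and sends $\Xi_W$ into $\xi^jB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_supports}(ii)]
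Put $j=n-c$, and suppose first that $\cX$ is strictly semistable. Then $W\subseteq V_j$. The linear forms $\lambda$ with $(\lambda\otimes1)(\Xi_W)\subseteq\xi^jB$ form a $G_K$-stable space, dual to a quotient $W'$ of $W$. By (A4) and exactness of $D_{\rm dR}$ we have $D_{\rm dR}(W')\subseteq W'\otimes\xi^jB$. So the weights of $W'$ are $\ge j$, hence all equal to $j$, and our hypothesis gives $W'=0$. Therefore $\operatorname{sp}(W)=0$ by Lemma \ref{lemma_quotient}, and Proposition \ref{prop_supports} applies.

In general, by \cite[Thm.~6.5]{dJ} there are a finite extension $K'/K$ and an alteration $f:\cX'\to\cX_{\roi_{K'}}$, with $\cX'$ projective and strictly semistable with geometrically connected generic fibre. The space of forms $\lambda$ depends only on the pair $(W,D_{\rm dR}(W)\otimes B)$, so the previous paragraph applies to $f^*W\cong W$.

Let $x\in H^n(X,\Z_p)$, and suppose that $f^*x$ mod $p^N$ is supported on a closed subset $Z'$ of codimension $\ge c$. Both special fibres have pure dimension $d$, so $f(Z')$ has codimension $\ge c$. On $X$ there is a trace map $Rf_*\Z/p^N\to\Z/p^N$ whose composite with the adjunction map is $\deg f$. Restricting its analytification to the tube of $Y\setminus f(Z')$, we see that $(\deg f)x$ mod $p^N$ is supported on $f(Z')$. As $\deg f$ is independent of $N$, this proves $W\subseteq N^c$.
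\end{proof}

\subsection{Supports bound the weights}\label{subsection_necessity}
Pulling back along an alteration can lower the codimension of a support. We get round this by restricting to a thickened linear section which misses all the supports at once.

\begin{proof}[Proof of Theorem \ref{thm_supports}(i)]
There is nothing to prove if $c=0$, and $N^c=0$ if $c>d=\dim X$. So let $1\le c\le d$, and put $r=d-c+1$. Choose finitely many integral classes spanning $W$, and closed subsets $Z_N\subseteq Y$ of dimension $<r$ which support all of them modulo $p^N$.

Embed $\cX$ in a projective space. Enlarging the residue field of $K$ changes neither the weights nor the vanishing on tubes. We may therefore assume that there are linear forms $\ell_1,\dots,\ell_r$ over $\roi_K$ whose reductions are generic over the original field $k$. Their common zero locus misses every $Z_N$. After a further finite extension of $K$, choose a strictly semistable alteration $f:\cX'\to\cX$.

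Let $\Kos$ be the Koszul complex on $\ell_1^m,\dots,\ell_r^m$. It has $\roi_\cX$ in degree $0$ and a sum of copies of $\roi_\cX(-im)$ in degree $-i$, for $1\le i\le r$. If $s\le c-1$, then $s-1+i<d$. So for large $m$ we have $H^{s-1+i}(X,\Omega^t(-im))=0$ by Serre duality and Serre vanishing. Thus the first of the maps
\begin{equation}\label{eq_koszul}
H^s(X,\Omega^t)\To H^s(X,\Omega^t\otimes\Kos)\To H^s(X',\Omega^t\otimes f^*\Kos)
\end{equation}
is injective for $s\le c-1$. The second is injective too, since the trace divided by $\deg f$ splits $\Omega^t_X\to Rf_*\Omega^t_{X'}$.

We now work on the formal completion of $\cX'_\roi$. The complex $R\nu_*\widehat\Z_p$ lies in degrees $\le e:=2d+1$, because quasi-compact rigid spaces of dimension $d$ over $C$ have cohomological dimension $\le2d$. By \cite[Lem.~6.9]{BMS1}, multiplication by $(\zeta_p-1)^e$ defines the first of the maps
\[R\nu_*\widehat\Z_p\To\widetilde\Omega\To\mathcal G:=\widetilde\Omega\otimes f^*\Kos.\]
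The complex $\mathcal G$ is supported on a closed subset of $Y'$ disjoint from each $f^{-1}(Z_N)$. Hence our chosen classes map to zero in $H^n(Y',\mathcal G/p^N)$ for all $N$. By properness $H^n(Y',\mathcal G)$ is a finitely presented $\roi$-module, so it is $p$-adically separated. It follows that $W\otimes C$ is killed by the natural map
\begin{equation}\label{eq_kill}
H^n(X,\Q_p)\otimes C=H^n(X,\widehat\roi_X)\To H^n(Y',\mathcal G)\ip.
\end{equation}

The canonical filtration on $\widetilde\Omega\ip$ gives a $G_K$-equivariant spectral sequence converging to the right side, with terms $H^s(X',\Omega^t\otimes f^*\Kos)(-t)$. It degenerates, since there are no non-zero equivariant maps $C(-t)\to C(-t')$ for $t\ne t'$. The map (\ref{eq_kill}) is compatible with the Hodge--Tate filtration on the left side, and induces (\ref{eq_koszul}) on graded pieces. So if $t$ is a weight of $W$, then (\ref{eq_koszul}) has a non-zero kernel for $s=n-t$. This forces $n-t\ge c$.
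\end{proof}

\subsection{Finiteness and dominoes}\label{subsection_finite}
From now on $\fX$ is smooth and proper. We need the domino numbers $T^{i,s}\ge0$ of $Y$, through the following facts from \cite[I.2, IV.3--4]{IR} and \cite[\S\S1--3]{Milne}.
\begin{itemize}
\item[(D1)] $T^{i,s}=0$ if and only if $d:H^s(Y,W\Omega^i)\to H^s(Y,W\Omega^{i+1})$ is zero. All $T^{i,s}$ vanish if and only if $Y$ is Hodge--Witt.
\item[(D2)] There is a connected unipotent perfect algebraic group $U^s(j)$ of dimension $T^{j-1,s}$ with the following property. For algebraically closed $k'\supseteq k$, the group $H^s(Y_{k'},W\Omega^j_{\log})$ contains $U^s(j)(k')$, and the quotient is a finitely generated $\Z_p$-module independent of $k'$.
\end{itemize}
Put $u^s(j)=\dim U^s(j)/p$. This is also the dimension of the $p$-torsion in $U^s(j)$, and it vanishes if and only if $T^{j-1,s}=0$.

\begin{proof}[Proof of Theorem \ref{thm_finite}]
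We use the notation of Proposition \ref{prop_app}. Let $P(j)$ be the pair
\[\phi,\ \xi^j:R\Gamma(Y,\Delta_j)/p\rightrightarrows R\Gamma(Y,\Delta_0)/p\]
over $\roi^\flat$. Both arrows become isomorphisms over $C^\flat$, so $P(j)$ is generically \'etale. Combine (\ref{eq_special}), (D2) and the long exact sequence for multiplication by $p$ on $W\Omega^j_{\log}$. This gives $\delta_{s+j}(P(j))=u^s(j)+u^{s+1}(j)$, and therefore
\[r_{s+j}(P(j))=u^s(j).\]

The case $t=0$ of the theorem is the finiteness of $H^s(Y,\Z/p)$. For $t\ge1$ let $P$ be the cone of the transition map $P(t-1)\to P(t)$. It is generically \'etale, and Theorem \ref{thm_BMS} gives
\[\Gamma(P,\roi^\flat)\simeq R\Gamma(Y,R^t\nu_*\Z/p)[-t].\]
Consider the pairs $(\phi,1)$ and $(\phi,\xi)$ on the module $\roi^\flat$, and the map $(\varpi,\mu)$ from the first to the second. The transition map factors through the tensor product of $P(t-1)$ with this map. Since $\varpi$ and $\mu$ vanish in $k$, the transition map becomes zero over $k$. Hence $\delta_i(P)=\delta_i(P(t))+\delta_{i+1}(P(t-1))$ for all $i$. The $\delta_i$ determine the $r_i$, so
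\[r_{s+t}(P)=r_{s+t}(P(t))+r_{s+t+1}(P(t-1))=u^s(t)+u^{s+2}(t-1).\]
By Proposition \ref{prop_app}, $H^s(Y,R^t\nu_*\Z/p)$ is finite if and only if $T^{t-1,s}=T^{t-2,s+2}=0$. With (D1), this proves the first assertion and the case $N=1$ of the second.

All terms of (\ref{ss}) are finite if and only if all $S(j)/p^N$ have finite cohomology. This condition is independent of $N$. Indeed, $S(j)/p^N$ is a successive extension of copies of $S(j)/p$, and conversely $S(j)/p=S(j)/p^N\otimes_{\Z/p^N}\Z/p$.
\end{proof}

\subsection{Degeneration}\label{subsection_degeneration}
By the crystalline comparison \cite[Thm.~14.3]{BMS1}, the isocrystal $D$ is now $H^n_{\rm crys}(Y/W(k))\ip$. Summing over its slopes with multiplicity, put
\[e_j^n=h^n_j-\sum_{\lambda<j}(j-\lambda).\]
This is the vertical distance between the lines of slope $j$ which support the Newton and Hodge polygons.

\begin{proposition}\label{prop_J}
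If $e_j^n=0$ then $J_j^n=0$. Otherwise $J^n_j$ is infinite dimensional over $\Q_p$.
\end{proposition}
\begin{proof}
By \cite[Prop.~4.13]{BMS1} there is a finite free Breuil--Kisin--Fargues module $L_0$ with $L_0\ip=\Lambda_0\ip$. Put $L_j=\phi^{-1}(L_0)\cap\xi^{-j}L_0$. Then $L_j[\tfrac1\xi]=L_0[\tfrac1\xi]$. By Lemma \ref{lemma_saturated}, $\xi^jL_j\ip$ is the kernel of a surjection from $L_0\ip$ onto a $B$-module of length $h^n_j$. Such a module is a sum of modules $A\ip/\xi^a$, so $L_j\ip$ is finite projective. Finally $L_j=L_j\ip\cap L_j[\tfrac1\xi]$. Thus $L_j$ is the module of sections of a vector bundle on the punctured spectrum of $A$, and it is finite free by K.~Kedlaya's lemma \cite[Lem.~4.6]{BMS1}. The determinant of $\xi^j:L_j\to L_0$ is invertible in $A[\tfrac1\xi]$, so it is a unit times $\xi^{h_j^n}$.

Let $Q$ be the cokernel of $g=\phi-\xi^j:L_j\to L_0$, so that $Q\ip=J_j^n$. Over $W(k)$, the map $\xi^j$ identifies the source with a sublattice of the target of colength $h_j^n$, and $g$ becomes $p^{-j}\phi-1$. By Lemma \ref{lemma_isocrystal}, $g$ is surjective over $W(k)$, or equivalently over $k$, if and only if $e_j^n=0$.

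Over $C^\flat$ the map $g$ is surjective with finite kernel. So Lemma \ref{lemma_additive} shows that $Q/p=0$ if $e^n_j=0$, and that $Q/p$ is infinite otherwise. In the first case $Q=0$ by $p$-completeness of $L_j$ and $L_0$.

In the second case, note that $Q[p]$ is a quotient of the kernel of $g$ mod $p$, which is finite. Hence the torsion subgroup of $Q$ is cofinitely generated, so finite modulo $p$. A torsion-free $\Z_p$-module of finite rank is also finite modulo $p$. As $Q/p$ is infinite, $Q\ip$ must be infinite dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_degeneration}]
By Theorem \ref{thm_BMS}, condition (i) says that $\rho$ is injective on every $H^n(S(j))\ip$, and (ii) says that all these spaces are finite dimensional. By Propositions \ref{prop_sequence} and \ref{prop_J}, each is equivalent to the vanishing of all $e^n_j$. We have $e^n_j=0$ for $j\le0$, and
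\[e^n_{t+1}-2e^n_t+e^n_{t-1}=h^{t,n-t}-m^{t,n-t},\]
so this vanishing is equivalent to (iii). If $Y$ is Hodge--Witt, then each $S(j)/p$ has finite cohomology by Theorem \ref{thm_finite}. The $p$-complete complex $S(j)$ then has finitely generated cohomology, which gives (ii).

Suppose that Hodge cohomology is torsion-free. By Lemma \ref{lemma_saturated}(ii) we may take $L_j=\Lambda^n_j$ in the previous proof; call the cokernel $Q^n_j$. By (\ref{eq_rho}), the kernel of $\rho$ on $H^{n+1}(S(j)/p^N)$ is $Q^n_j/p^N$, and its kernel on $H^{n+1}(S(j))$ is $Q^n_j$. We saw that $Q^n_j=0$ if $e^n_j=0$, while $Q^n_j/p$ is infinite otherwise. So degeneration with any one of the coefficient rings is equivalent to (iii). So is finiteness of all $H^n(S(j)/p)$, which by Theorem \ref{thm_finite} means that $Y$ is Hodge--Witt.
\end{proof}

\section{Addendum}\label{section_addendum}

\subsection{The excluded quotient}\label{subsection_sharp}
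In the situation of Theorem \ref{thm_supports}, let $W$ be the largest subrepresentation with weights $\le n-c$. Let $W^0$ be the kernel of the map to its largest quotient having all weights equal to $n-c$. Then $W^0$ has no such quotient, and the theorem says that
\[W^0\subseteq N^cH^n(X,\Q_p)\subseteq W.\]

Weights alone cannot decide what happens in between. The class of an algebraic cycle of codimension $c$ on $X$ lies in $N^cH^{2c}$ and has weight $c$. On the other hand, let $\cX$ be an elliptic curve with ordinary reduction, and take $n=c=1$. Then $W=H^1(Y,\Q_p)$ is a line. For every dense open $U\subseteq Y$ the maps
\[H^1(Y,\Z/p^N)\To H^1(U,\Z/p^N)\To H^1(U,R\nu_*\Z/p^N)\]
are injective, so $N^1H^1=0$.

For an example with arbitrary reduction, let $X$ be a smooth hypersurface of degree $e$ in $\mathbb P^{n+1}$, with $1\le c$ and $ce\le n+1$. Its primitive cohomology has weights $\le n-c$. For every projective model, it therefore lies in $N^{c-1}$, and it lies in $N^c$ unless it has a non-zero quotient with the single weight $n-c$.

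\subsection{K3 surfaces}
Let $\fX$ be a formal K3 surface over $\roi$; its Hodge cohomology is torsion-free. If $Y$ has finite height, then (\ref{ss}) consists of finite groups and degenerates at $E_2$, for all $p$ and $N$. If $Y$ is supersingular, then its only non-zero domino number is $T^{0,2}=1$. So exactly two terms modulo $p$ are infinite, and they are joined by
\[d_2:H^0(Y,R^2\nu_*\Z/p)\To H^2(Y,R^1\nu_*\Z/p).\]
This map has finite kernel, and it is surjective because $H^3(X,\Z/p)=0$.

\appendix
\section{Additive equations over $\roi^\flat$ and $W(k)$}
Write $R=\roi^\flat$ and $F=C^\flat$. Since $R$ is a henselian valuation ring and $F$ is algebraically closed, every $k$-point of a finitely presented $R$-scheme at which the scheme is flat lifts to an $R$-point.

\begin{lemma}\label{lemma_additive}
Let $f:\Ga^a\to\Ga^b$ be a homomorphism of group schemes over $R$. Let $\alpha$ and $\beta$ be the dimensions of the images of $f_F$ and $f_k$.
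\begin{enumerate}
\item If $a=b=\beta$, then $f(R^a)=R^b$.
\item We have $\alpha\ge\beta$, with equality if and only if $f(R^a)$ has finite index in $f(F^a)\cap R^b$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): The fibre of $f$ over an $R$-point is cut out by $a$ equations in $\mathbb A^a_R$, and its special fibre is finite and non-empty. It is therefore a relative complete intersection, hence flat, along its special fibre. So it has an $R$-point.

(ii): Let $H\subseteq\mathbb A^b_R$ be the schematic closure of the image of $f_F$. It is flat and of finite type over a valuation ring, hence finitely presented. Its special fibre contains $0$, so has dimension $\alpha$. We have $H(R)=f(F^a)\cap R^b$, and this group surjects onto $H(k)$, which contains $f(k^a)$. Thus $\alpha\ge\beta$, and the index is infinite if $\alpha>\beta$.

Suppose that $\alpha=\beta$. The map $f_k$ is a matrix of rank $\beta$ over the skew field of fractions of $\operatorname{End}(\mathbb G_{a,k})$. Choosing an invertible $\beta\times\beta$ submatrix gives a coordinate inclusion $i:\Ga^\beta\to\Ga^a$ and a coordinate projection $q:\Ga^b\to\Ga^\beta$ such that $qfi$ is surjective over $k$. By (i) it is surjective on $R$-points. In particular $q:H_F\to\mathbb G_{a,F}^\beta$ is dominant, so it has finite kernel. For $h\in H(R)$, choose $z\in R^\beta$ with $qfi(z)=q(h)$. Then $h-fi(z)$ lies in this finite kernel, so the index is finite.
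\end{proof}

A {\em pair} $P$ over $R$ consists of perfect complexes $P_1,P_0$, a $\phi$-semilinear map $u:P_1\to P_0$ and a linear map $v:P_1\to P_0$. Cones and tensor products of pairs are formed termwise. For an $R$-algebra $R'$ put
\[\Gamma(P,R')=\fib(u-v:P_1\otimes R'\To P_0\otimes R').\]
Represent $P_1,P_0$ by bounded complexes of finite free modules and $u,v$ by chain maps. Then $\Gamma(P,R')=G^\bullet(R')$ for a bounded complex of group schemes $G^i=\Ga^{m_i}$ over $R$.

Let $\delta_i(P)$ be the dimension of the algebraic group $H^i(G_k^\bullet)$. It depends only on the functor $k'\mapsto H^i\Gamma(P,k')$ on algebraically closed extensions of $k$. Indeed, it is the least integer $\delta$ such that every element comes from an algebraically closed subfield of transcendence degree $\le\delta$ over $k$. Call $P$ {\em generically \'etale} if $u$ and $v$ become isomorphisms over $F$.

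\begin{proposition}\label{prop_app}
Let $P$ be generically \'etale. There is a unique finitely supported sequence of integers $r_i(P)$ such that $\delta_i(P)=r_i(P)+r_{i+1}(P)$ for all $i$. These integers are non-negative, and $H^i\Gamma(P,R)$ is finite if and only if $r_i(P)=0$.
\end{proposition}
\begin{proof}
Uniqueness is clear. Let $\alpha_i,\beta_i$ be the numbers attached by Lemma \ref{lemma_additive} to $d:G^{i-1}\to G^i$, and put $r_i=\alpha_i-\beta_i\ge0$. By Lang's theorem $G^\bullet(F)$ has finite cohomology, so $m_i=\alpha_i+\alpha_{i+1}$. Therefore $\delta_i=m_i-\beta_i-\beta_{i+1}=r_i+r_{i+1}$.

The same finiteness shows that $dG^{i-1}(F)\cap G^i(R)$ has finite index in the cocycles of $G^i(R)$. The last assertion now follows from Lemma \ref{lemma_additive}(ii).
\end{proof}

\begin{lemma}\label{lemma_isocrystal}
Let $(D,\Phi)$ be an isocrystal over $k$, and let $L'\subseteq L$ be lattices with $\Phi(L')\subseteq L$. Then $\Phi-1:L'\to L$ is surjective if and only if $L/L'$ has length $\sum_{\lambda<0}|\lambda|$, where $\lambda$ runs through the slopes of $\Phi$ with multiplicity.
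\end{lemma}
\begin{proof}
We first find lattices $M'\subseteq M$ of this colength for which $\Phi-1:M'\to M$ is surjective. On the part of slopes $\ge0$, let $M'=M$ be any $\Phi$-stable lattice. On the part of slopes $<0$, let $M'$ be stable under $\Phi^{-1}$ and put $M=\Phi(M')$; there $\Phi-1=\Phi(1-\Phi^{-1})$ is bijective. After scaling, we may assume that $M'\subseteq L'$ and $M\subseteq L$.

The map in the statement has the same cokernel as $\Phi-1:L'/M'\to L/M$. This is a homomorphism of connected perfect algebraic groups, whose dimensions are the lengths of the two modules. Its kernel is a torsion quotient of the finitely generated $\Z_p$-module $(L')^{\Phi=1}$, so it is finite. The homomorphism is thus surjective exactly when the two lengths agree, that is, when $L/L'$ and $M/M'$ have the same length.
\end{proof}

\end{document}
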